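\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ddbar}{\sqrt{-1}\partial\bar{\partial}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Multiplier submodule sheaves and Seshadri constants]
{Multiplier submodule sheaves, Seshadri constants and a conjecture of Popa--Schnell}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study how much positivity makes the multiplier submodule sheaves of singular Nakano positive metrics, and their direct images, globally generated at a given point, which may lie in the singular set of the metric. We prove a sufficient condition in terms of the successive minima of the polarization, and show that its leading term, given by the Seshadri constant, is also necessary. As applications, we disprove the relative Fujita conjecture of Popa--Schnell in every dimension at least two and for every power of the canonical bundle, determine the optimal twist on surfaces up to an additive constant, and give a corrected effective bound for pluricanonical direct images.
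\end{abstract}

\maketitle

\section{Introduction}

Effective global generation is one of the main uses of multiplier ideal sheaves (see e.g. \cite{Dem92,AS,Siu98,Laz}). Its model is Fujita's freeness conjecture \cite{Fujita}: if $L$ is an ample line bundle on an $n$-dimensional projective manifold $X$, then $K_X\otimes L^l$ is globally generated for $l\ge n+1$. In order to treat such problems for vector bundles, de Cataldo \cite{CA} introduced singular Nakano positive metrics $h$ and their multiplier submodule sheaves $\mathcal{E}(h)$. Much is now known about these sheaves locally. Guan--Mi--Yuan \cite{GMY} proved a concavity property of the associated minimal $L^2$ integrals and derived effective strong openness from it (see also \cite{Ina,LXYZ}).

For direct images, Popa--Schnell \cite[Conjecture 1.3]{PS} proposed the following relative form of Fujita's conjecture (Conjecture P--S for short): if $\pi:Y\to X$ is a morphism of projective manifolds and $k\ge1$, then
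$$\pi_*K_Y^{k}\otimes L^l\ \text{ is globally generated for all }\ l\ge k(n+1).$$
They proved this when $L$ is also globally generated. Kawamata \cite{Kaw} had treated the case where $k=1$, $n\le4$ and $\pi$ is smooth outside a normal crossing divisor of $X$. Deng \cite{Deng}, Dutta \cite{Dutta}, Dutta--Murayama \cite{DM} and Iwai \cite{Iwai} obtained generation at general points, with bounds depending only on $n$ and $k$.

In this article, we consider \textbf{arbitrary} points and show that the twist which is needed is governed by the Seshadri constant. In particular Conjecture P--S is false, and it remains false with any other bound depending only on $n$ and $k$. We know of no earlier counterexample in characteristic zero.

\subsection{Singular hermitian metrics on vector bundles}

Let $Y$ be a projective manifold of dimension $n'$, and let $E$ be a holomorphic vector bundle on $Y$. Let $h$ be a measurable metric on $E$ which is locally bounded below by a continuous metric. The sheaf $\mathcal{E}(h)$ consists of the holomorphic germs $e$ for which $|e|^2_h$ is locally integrable. If $f$ is an $E$-valued $(n',0)$ form, we regard $|f|^2_h$ as an $(n',n')$ form.

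The positivity of $h$ will enter only through the $L^2$ estimate, as in \cite{DNWZ,Ina}.

\begin{Definition}\label{def:nak}
Let $\theta$ be a smooth closed real $(1,1)$ form on $Y$. We write $\Theta_h\ge_{Nak}\theta$ if there is a nonempty Zariski open set $Y^\circ\subset Y$ with the following property. Let $W\subset Y^\circ$ be a Stein open set, let $\Phi$ be a smooth function on $W$ with $\gamma:=\theta+\ddbar\Phi>0$, and let $v$ be a smooth $\bar\partial$-closed $E$-valued $(n',1)$ form on $W$. Then $\bar\partial u=v$ has a solution satisfying
$$\int_W|u|^2_he^{-\Phi}\le\int_W|v|^2_{\gamma,h}e^{-\Phi}dV_\gamma$$
whenever the right hand side is finite.
\end{Definition}

\begin{Remark}\label{rem:nak}
By the H\"ormander--Demailly estimate \cite{Dem82}, the condition holds when $h$ is smooth with curvature at least $\theta\otimes Id_E$ in the sense of Nakano. It also holds when $E$ is a line bundle and the curvature current of $h$ is at least $\theta$. The estimate passes to the increasing limits used in \cite{CA} and \cite{GMY} (see \cite[Section 4]{CA} and \cite[Lemmas 9.9 and 9.10]{GMY}), so the singular metrics of those papers are covered as well.
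\end{Remark}

\subsection{Main result: global generation and successive minima}\label{sec:main}

Let $X$ be an $n$-dimensional projective manifold, let $L$ be an ample line bundle on $X$, and let $\omega>0$ be the curvature form of a smooth metric on $L$. Fix $x\in X$ and denote its maximal ideal by $\fm$. We say that a sheaf $\cF$ \emph{generates $s$-jets at $x$} if the map $H^0(X,\cF)\to\cF_x/\fm^{s+1}\cF_x$ is onto. All stalks below are finitely generated. Hence, by Nakayama's lemma, the case $s=0$ means that $\cF$ is globally generated at $x$.

\begin{Definition}
For $1\le j\le n$, let $\varepsilon_j=\varepsilon_j(L,x)$ be the supremum of $p/k$ over all positive integers $p,k$ such that the common zero set of $H^0(X,L^k\otimes\fm^p)$ has dimension at most $j-1$ at $x$.
\end{Definition}

These are the successive minima of Ambro--Ito \cite{AI}, listed in increasing order. The first one is Demailly's Seshadri constant \cite{Dem92}:
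$$\varepsilon_1=\varepsilon(L,x):=\inf_{C\ni x}\frac{L\cdot C}{\mult_xC},$$
where $C$ runs over the irreducible curves through $x$. Indeed, intersecting with $C$ gives $\varepsilon_1\le\varepsilon(L,x)$. Conversely, if $p/k<\varepsilon(L,x)$, then the line bundle defined by $L^k\otimes\fm^p$ on the blow-up of $x$ is ample. A count of sections gives $\varepsilon_n\ge(L^n)^{1/n}$.

Let $\pi:Y\to X$ be a surjective morphism, for instance the identity, and denote
$$\cF:=\pi_*\big(K_Y\otimes\mathcal{E}(h)\big).$$
The first main result makes no assumption on the singularities of $h$ or $\pi$ over $x$.

\begin{Theorem}\label{thm:suff}
Let $s\ge0$ be an integer. Assume that $\Theta_h\ge_{Nak}t\pi^*\omega$ for a real number
\begin{equation}\label{eq:t}
t>\frac{s+1}{\varepsilon_1}+\frac1{\varepsilon_2}+\dots+\frac1{\varepsilon_n}.
\end{equation}
Then $\cF$ generates $s$-jets at $x$.
\end{Theorem}

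The second shows that the leading term in \eqref{eq:t} is needed on every polarized manifold of dimension at least two, at every point.

\begin{Theorem}\label{thm:nec}
Let $n\ge2$ and $s\ge0$, and let $l$ be a positive integer with $l<\frac{s+1}{\varepsilon_1}$. Then there exist a projective manifold $Y$ and a generically finite surjective morphism $\pi:Y\to X$ such that $\pi_*K_Y\otimes L^l$ does not generate $s$-jets at $x$.
\end{Theorem}

\begin{Remark}
The classical condition is $t>(n+s)/\varepsilon_1$. It is due to Demailly \cite{Dem92} for adjoint line bundles; see \cite{Siu98} for the generation of multiplier ideal sheaves, and \cite{Deng,DM} for direct images at general points. Condition \eqref{eq:t} is weaker unless all $\varepsilon_j$ coincide. The strict inequality in \eqref{eq:t} cannot be relaxed, as $E=\cO(n+s)$ on $X=Y=\mathbb{P}^n$ shows. We do not determine what happens between the bounds of the two theorems.
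\end{Remark}

\subsection{Applications}

\subsubsection{A negative answer to Conjecture P--S}

Miranda showed that Seshadri constants on surfaces can be arbitrarily small (see \cite[Example 5.2.1]{Laz}). Thus Theorem \ref{thm:nec} disproves Conjecture P--S for $k=1$. On Miranda's surfaces there is an explicit version of the construction, which works for all $k$ at once.

\begin{Theorem}\label{thm:PS}
For any integers $n\ge2$ and $m\ge1$, there exist an $n$-dimensional projective manifold $X$, an ample line bundle $L$ on $X$, and a surjective morphism $\pi:Y\to X$ from a projective manifold, such that for all $k\ge1$ and all $l\le m$,
$$\pi_*K_Y^k\otimes L^l\ \text{ is not globally generated.}$$
One can take $\pi$ to be generically finite. One can also take $\pi$ to have connected fibers and relative dimension one.
\end{Theorem}

\begin{Remark}\label{rem:ideal}
The same failure occurs for multiplier ideal sheaves on $X$ itself. For any $m$, there are a surface $X$, an ample line bundle $L$, and a line bundle $E$ with a semipositive singular metric $h$, such that $K_X\otimes\mathcal{E}(h)\otimes L^l$ is not globally generated for any $l\le m$. These examples have no bearing on Fujita's conjecture itself.
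\end{Remark}

\subsubsection{The optimal twist}

Let $m_s(L,x)$ be the least positive integer $m$ such that $\pi_*K_Y\otimes L^l$ generates $s$-jets at $x$ for all $l\ge m$ and all surjective morphisms $\pi:Y\to X$ from projective manifolds.

\begin{Corollary}\label{cor:opt}
If $n\ge2$, then
$$0\le m_s(L,x)-\frac{s+1}{\varepsilon(L,x)}\le1+\frac1{\varepsilon_2}+\dots+\frac1{\varepsilon_n}.$$
If $n=2$, the right hand side is at most $2$, and each sheaf $\pi_*K_Y\otimes L^3$ is globally generated outside a finite set.
\end{Corollary}

\subsubsection{An effectiveness result for pluricanonical direct images}

Denote
$$\tau(L):=\sup_{x\in X}\sum_{j=1}^n\frac1{\varepsilon_j(L,x)}.$$
This number is finite because $L$ is ample. Conjecture P--S becomes true for surjective morphisms when $n$ is replaced by $\tau(L)$.

\begin{Corollary}\label{cor:pluri}
Let $\pi:Y\to X$ be a surjective morphism of projective manifolds, and let $k\ge1$. Then $\pi_*K_Y^k\otimes L^l$ is globally generated for all $l\ge k(\tau(L)+1)$.
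\end{Corollary}

If $L$ is globally generated, then $\varepsilon(L,x)\ge1$ for all $x$, so $\tau(L)\le n$. In that case the bound $k(n+1)$ is due to Popa--Schnell \cite{PS}.

\section{Preparations}

\subsection{$L^2$ methods}

In Sections 2.1 and 2.2 we keep the notation of Section \ref{sec:main} and assume that $\Theta_h\ge_{Nak}t\pi^*\omega$, where $t>0$. A function on $X$ and its pull-back to $Y$ are denoted by the same letter. A \emph{form} is an $E$-valued $(n',0)$ form.

We call a quasi-plurisubharmonic function $\varphi$ on an open subset of $X$ \emph{admissible} if $t\omega+\ddbar\varphi\ge0$ and $\varphi$ is smooth outside a nowhere dense analytic subset. The following standard lemma is proved in the appendix.

\begin{Lemma}\label{lem:L2}
Let $U$ be either $X$ or a coordinate ball in $X$, and let $Z\subsetneq U$ be an analytic subset. Let $\Phi$ be admissible on $U$ and smooth on $U\backslash Z$. Let $\chi:U\backslash Z\to[0,1]$ be a smooth function such that
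$$\sqrt{-1}\partial\chi\wedge\bar\partial\chi\le A\,(t\omega+\ddbar\Phi)\quad\text{on }U\backslash Z$$
for a constant $A$. Let $U'\subset U$ be an open set containing the closure of $\{\chi\ne0\}$ in $U$, and let $f$ be a holomorphic form on $\pi^{-1}(U')$ with
$$I:=\int_{\pi^{-1}(\{d\chi\ne0\})}|f|^2_he^{-\Phi}<+\infty.$$
Then there is a holomorphic form $F$ on $\pi^{-1}(U)$ such that
$$\int_{\pi^{-1}(U)}|F-\chi f|^2_he^{-\Phi}\le AI.$$
\end{Lemma}

\subsection{Properties of the $\cO_{X,x}$-modules $\cF[\varphi]$}

Let $\varphi$ be a measurable function which is bounded above near $x$. Let $\cF[\varphi]$ be the set of germs $f\in\pi_*(K_Y\otimes E)_x$ such that
$$\int_{\pi^{-1}(U)}|f|^2_he^{-\varphi}<+\infty$$
for some neighborhood $U$ of $x$. It is a submodule of $\cF[0]=\cF_x$. We have $\cF[\varphi_1]\subset\cF[\varphi_2]$ if $\varphi_1\le\varphi_2+O(1)$. Moreover,
\begin{equation}\label{eq:principal}
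\cF[\varphi+\log|w|^2]=w\,\cF[\varphi]\quad\text{for any nonzero }w\in\cO_{X,x},
\end{equation}
because $h$ is locally bounded below and $L^2$ holomorphic forms extend across analytic sets.

The next lemma is related to Skoda's division theorem \cite{Skoda} and to the summation formula for multiplier ideals \cite{Mus,Tak}. We prove it by cutting off along the sublevel sets of a difference $\rho-\log|w|^2$, the device used in \cite[Section 2]{GMY}.

\begin{Lemma}\label{lem:div}
Let $\varphi$ be admissible near $x$. Let $\rho$ be plurisubharmonic near $x$ and smooth outside a nowhere dense analytic subset. Let $w\in\cO_{X,x}$ be nonzero, and put $\sigma:=\log(|w|^2+e^\rho)$. If $q\ge0$ and $c>q+1$, then
$$\cF[\varphi+c\sigma]\subset w\,\cF[\varphi+(c-1)\sigma]+\cF[\varphi+q\rho].$$
\end{Lemma}

\begin{proof}
Let $f\in\cF[\varphi+c\sigma]$. Choose a ball $U\ni x$ on which all the data are defined, $\sigma$ is bounded above, and $\int_{\pi^{-1}(U)}|f|_h^2e^{-\varphi-c\sigma}<+\infty$. Let $Z\subsetneq U$ be an analytic subset which contains $\{w=0\}$ and outside which $\varphi$ and $\rho$ are smooth. Put
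$$\Psi:=\rho-\log|w|^2,\qquad\Phi:=\varphi+\log|w|^2+q\rho+(c-1-q)\sigma.$$
Then $\Phi$ is admissible. On $U\backslash Z$ the function $\Psi$ is plurisubharmonic, and $\sigma=\log|w|^2+\log(1+e^\Psi)$. Hence
\begin{equation}\label{eq:hess}
t\omega+\ddbar\Phi\ge(c-1-q)\frac{e^\Psi}{(1+e^\Psi)^2}\sqrt{-1}\partial\Psi\wedge\bar\partial\Psi.
\end{equation}

Let $b:\mathbb{R}\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,+\infty)$. Put $\chi:=b(\Psi)$. Where $d\chi\ne0$ we have $0<\Psi<1$, so $\Phi=\varphi+c\sigma+O(1)$ there. By \eqref{eq:hess}, Lemma \ref{lem:L2} applies with $U'=U$. It gives a holomorphic form $F$ on $\pi^{-1}(U)$ such that $u:=F-\chi f$ satisfies $\int|u|^2_he^{-\Phi}<+\infty$.

Put $\varphi_1:=\varphi+\log|w|^2+(c-1)\sigma$. Since $\rho\le\sigma$, we have $\Phi\le\varphi_1$. Where $\chi\ne0$ we have $\sigma\le\log|w|^2+O(1)$, so $\varphi+c\sigma\le\varphi_1+O(1)$. Thus $F=\chi f+u$ belongs to $\cF[\varphi_1]$, which equals $w\cF[\varphi+(c-1)\sigma]$ by \eqref{eq:principal}.

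Put $\varphi_2:=\varphi+q\rho$. We have $\Phi\le\varphi_2+O(1)$. Where $\chi\ne1$ we have $\sigma\le\rho+O(1)$, so $\varphi+c\sigma\le\varphi_2+O(1)$. Thus $f-F=(1-\chi)f-u$ belongs to $\cF[\varphi_2]$.
\end{proof}

\begin{Lemma}\label{lem:iter}
Let $\varphi$ and $\rho$ be as in Lemma \ref{lem:div}, and let $z_1,\dots,z_n$ be coordinates centered at $x$. For $0\le d\le n$ put
$$\sigma_d:=\log(|z_1|^2+\dots+|z_d|^2+e^\rho).$$
If $s\ge0$ is an integer, $q\ge0$ and $c>d+s+q$, then
$$\cF[\varphi+c\sigma_d]\subset\fm^{s+1}\cF_x+\cF[\varphi+q\rho].$$
\end{Lemma}

\begin{proof}
We use induction on $d+s$. The case $d=0$ is clear, since $\sigma_0=\rho$ and $c>q$. Let $d\ge1$, and choose $c'$ with $d-1+s+q<c'<c-1$. Lemma \ref{lem:div}, with $(z_d,\sigma_{d-1},c')$ in place of $(w,\rho,q)$, gives
$$\cF[\varphi+c\sigma_d]\subset z_d\,\cF[\varphi+(c-1)\sigma_d]+\cF[\varphi+c'\sigma_{d-1}].$$
The second term is handled by the case $(d-1,s)$. The first term lies in $\fm\cF_x$, which suffices if $s=0$. If $s\ge1$, it is handled by the case $(d,s-1)$.
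\end{proof}

Part $(1)$ of the following proposition is a form of Skoda's theorem. Part $(2)$ says that, modulo $\fm^{s+1}\cF_x$, a pole of order greater than $d+s$ at $x$ can be exchanged for a pole of a fixed small order along a $d$-dimensional set.

\begin{Proposition}\label{prop:exchange}
Let $s\ge0$ be an integer.

$(1)$ If $c>n+s$, then $\cF[c\log|z|^2]\subset\fm^{s+1}\cF_x$.

$(2)$ Let $1\le d\le n-1$ and $c>d+s$. Let $g=(g_1,\dots,g_r)$ be a tuple of germs in $\fm$ whose common zero set $V$ has dimension at most $d$. Then there exists $\delta>0$ such that
$$\cF[\varphi+c\log|z|^2]\subset\fm^{s+1}\cF_x+\cF[\varphi+\delta\log|g|^2]$$
holds for \textbf{every} admissible $\varphi$.
\end{Proposition}

\begin{proof}
$(1)$ In Lemma \ref{lem:iter} take $\varphi=0$, $d=n$, $q=(c-n-s)/2$ and $\rho=\frac{s+1}q\log|z_1|^2$. We have $\log|z|^2\le\sigma_n$, and $\cF[q\rho]=z_1^{s+1}\cF_x$ by \eqref{eq:principal}. This gives $(1)$.

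$(2)$ The tangent cone of $V$ has dimension at most $d$. After a linear change of coordinates, it meets $\{z'=0\}$ only at the origin, where $z'=(z_1,\dots,z_d)$. Then $|y|\le C_1|y'|$ for $y\in V$ near $x$. Applying this to a point $y\in V$ nearest to $z$, we get
$$|z|\le C_1|z'|+(C_1+1)\operatorname{dist}(z,V).$$
By the {\L}ojasiewicz inequality, $\operatorname{dist}(z,V)\le C_2|g(z)|^\kappa$ near $x$ for some $\kappa>0$. Hence $\log|z|^2\le\sigma_d+O(1)$ for $\rho=\kappa\log|g|^2$. Lemma \ref{lem:iter} with $q=(c-d-s)/2$ gives the assertion, with $\delta=q\kappa$.
\end{proof}

\subsection{Two lemmas on coverings}

For an effective $\mathbb{Q}$-divisor $\Delta$, let $\cJ(\Delta)$ be its multiplier ideal sheaf. The following lemma is the computation of \cite[\S3]{EV}, applied on a log resolution.

\begin{Lemma}[see \cite{EV}]\label{lem:cyclic}
Let $M$ be a line bundle on a projective manifold $X_1$. Let $N\ge2$ and $B\in|M^N|$. Let $g:Y'\to X_1$ be a resolution of the normalized cyclic covering of degree $N$ defined by $B$, where $Y'$ may be disconnected. Then
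$$g_*K_{Y'}\cong\bigoplus_{i=0}^{N-1}K_{X_1}\otimes M^i\otimes\cJ\big(\tfrac iNB\big).$$
\end{Lemma}

\begin{Lemma}\label{lem:lift}
Let $n\ge2$, and let $\nu:\tilde C\to C$ be the normalization of an irreducible curve $C\subset X$ through $x$. Then there exist an $n$-dimensional projective manifold $X_1$ containing $\tilde C$ as a submanifold, and a surjective morphism $p:X_1\to X$, such that $p|_{\tilde C}=\nu$ and $p^{-1}(x)$ is finite.
\end{Lemma}

\begin{proof}
Embed $\tilde C$ in $X\times\mathbb{P}^3$ by means of $\nu$ and an embedding into $\mathbb{P}^3$.

Consider a projective manifold of dimension at least $3$ which contains $\tilde C$. In it, a general hypersurface of large degree through $\tilde C$ is connected, and it is smooth outside $\tilde C$ by Bertini's theorem. It is also smooth along $\tilde C$, because a general section of a globally generated bundle of rank at least $2$ on a curve has no zeros.

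Take three such hypersurface sections in succession. Let $X_1$ be the result, and let $p$ be the projection to $X$. Since $\tilde C$ meets $\{x\}\times\mathbb{P}^3$ in a finite set, each step lowers the dimension of the fiber over $x$ by one. Hence $p^{-1}(x)$ is finite and nonempty. Therefore $p$ is generically finite, and so it is surjective.
\end{proof}

\section{Proof of Theorem \ref{thm:suff}}

\emph{Step 1: Choice of weights.}

By \eqref{eq:t}, we can find a real number $a>1$ and positive integers $p_j,k_j$ $(1\le j\le n)$ with two properties. First, the common zero set of $H^0(X,L^{k_j}\otimes\fm^{p_j})$ has dimension at most $j-1$ at $x$. Second,
\begin{equation}\label{eq:budget}
\sum_{j=1}^nb_j\frac{k_j}{p_j}<t,\qquad\text{where }b_1:=a(s+1),\quad b_2=\dots=b_n:=a.
\end{equation}
Let $(g_{j,i})_i$ be a basis of $H^0(X,L^{k_j}\otimes\fm^{p_j})$, and put
$$\psi_j:=\frac1{p_j}\log\sum_i|g_{j,i}|^2,$$
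where the norms come from the smooth metric of $L$. Then $\psi_j$ is bounded above on $X$, we have $\frac{k_j}{p_j}\omega+\ddbar\psi_j\ge0$, and $\psi_j\le\log|z|^2+O(1)$ near $x$. In particular,
\begin{equation}\label{eq:lelong}
b_1\psi_1+\dots+b_d\psi_d\le a(d+s)\log|z|^2+O(1)\qquad(1\le d\le n).
\end{equation}
By \eqref{eq:budget}, every function $\Phi=\sum_jr_j\psi_j$ with $0\le r_j\le b_j$ is admissible, and $t\omega+\ddbar\Phi$ dominates a positive multiple of $\omega$.

Let $\cN\subset\cF_x$ be the sum of $\fm^{s+1}\cF_x$ and the vector space of germs of global sections of $\cF$. We have to show that $\cN=\cF_x$. We prove the following statement by induction on $d=1,\dots,n$.

\smallskip
$(S_d)$ \emph{If $\varphi=\sum_{j>d}r_j\psi_j$ with $0\le r_j\le b_j$, then}
$$\cF[\varphi]\subset\cN+\cF[\varphi+b_1\psi_1+\dots+b_d\psi_d].$$

\emph{Step 2: Proof of $(S_1)$.}

Let $f\in\cF[\varphi]$. Choose a ball $U'\ni x$ such that $\int_{\pi^{-1}(U')}|f|^2_he^{-\varphi}<+\infty$ and $\psi_1$ is smooth on $U'\backslash\{x\}$. Let $\chi:X\to[0,1]$ be a smooth function which has compact support in $U'$ and equals $1$ near $x$. Then $\psi_1$ is bounded on $\{d\chi\ne0\}$.

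Lemma \ref{lem:L2}, with $U=X$ and $\Phi=\varphi+b_1\psi_1$, gives a holomorphic form $F$ on $Y$ such that $\int_Y|F-\chi f|^2_he^{-\Phi}<+\infty$. Since $\Phi$ and $\varphi$ are bounded above, $F$ is a global section of $\cF$. The germ of $f-F$ at $x$ lies in $\cF[\Phi]$. This proves $(S_1)$.

\smallskip
\emph{Step 3: $(S_d)$ implies $(S_{d+1})$.}

Let $d<n$, and let $\varphi=\sum_{j>d+1}r_j\psi_j$ with $0\le r_j\le b_j$. For $0\le r\le b_{d+1}$, statement $(S_d)$ applies to $\varphi_r:=\varphi+r\psi_{d+1}$. Together with \eqref{eq:lelong}, it gives
$$\cF[\varphi_r]\subset\cN+\cF[\varphi_r+a(d+s)\log|z|^2].$$
The polar set of $\psi_{d+1}$ has dimension at most $d$ at $x$, and $a(d+s)>d+s$. By Proposition \ref{prop:exchange}$(2)$, there is $\delta>0$, independent of $r$, such that
$$\cF[\varphi_r]\subset\cN+\cF[\varphi_r+\delta\psi_{d+1}]\qquad(0\le r\le b_{d+1}).$$
Using this finitely many times, starting from $r=0$, we obtain
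$$\cF[\varphi]\subset\cN+\cF[\varphi+b_{d+1}\psi_{d+1}].$$
One more application of $(S_d)$, now to $\varphi+b_{d+1}\psi_{d+1}$, gives $(S_{d+1})$.

\smallskip
\emph{Step 4: Conclusion.}

By $(S_n)$, inequality \eqref{eq:lelong} and Proposition \ref{prop:exchange}$(1)$,
$$\cF_x=\cF[0]\subset\cN+\cF[a(n+s)\log|z|^2]\subset\cN.$$
This completes the proof of Theorem \ref{thm:suff}. \qed

\section{Proof of Theorem \ref{thm:nec}}

Replacing $L$ by $L^l$, we may assume that $l=1$. Then there is an irreducible curve $C\ni x$ with $L\cdot C<(s+1)\mult_xC$. Take $\tilde C\subset X_1$ and $p:X_1\to X$ as in Lemma \ref{lem:lift}. Let $D$ be the divisor on $\tilde C$ defined by the ideal $\fm^{s+1}\cO_{\tilde C}$. Then
\begin{equation}\label{eq:degD}
\deg D=(s+1)\mult_xC>\deg\nu^*L.
\end{equation}
We will construct a twisted multiplier ideal sheaf on $X_1$ whose global sections restrict to sections of $K_{\tilde C}(D)$. By the residue theorem, such sections cannot take arbitrary values on $D$. We use additive notation for line bundles when convenient.

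\smallskip
\emph{Step 1: Choice of divisors.}

Let $H$ be a very ample line bundle on $X_1$ such that $H\otimes\mathcal{I}_{\tilde C}$ is globally generated. Choose general sections $h_1,\dots,h_{n-1}$ of this sheaf, with divisors $H_1,\dots,H_{n-1}$. Their differentials are linearly independent at the points of $D$. Let $B_0$ be the zero divisor of $dh_1\wedge\dots\wedge dh_{n-1}$ on $\tilde C$. It is disjoint from $D$, and adjunction gives
$$\big(K_{X_1}+(n-1)H\big)|_{\tilde C}\sim K_{\tilde C}+B_0.$$

Let $G$ be an ample line bundle on $X_1$ such that $G|_{\tilde C}+\nu^*L-D$ is base point free. Choose a member $B_1$ of this linear system which is disjoint from $D$. Put $M:=(n-1)H+G$ and $B:=B_0+B_1$. Then
\begin{equation}\label{eq:adj}
(K_{X_1}+M+p^*L)|_{\tilde C}-B\sim K_{\tilde C}+D.
\end{equation}

By \eqref{eq:degD}, the line bundle $G|_{\tilde C}-B_1\sim D-\nu^*L$ has positive degree. For large $k$, the system $|k(G|_{\tilde C}-B_1)-B_{\rm red}|$ is therefore base point free, and all sections of $kG|_{\tilde C}$ extend to $X_1$. Fix such a $k$. We obtain $g\in H^0(X_1,kG)$ which vanishes at no point of $D$ and satisfies
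\begin{equation}\label{eq:g}
\operatorname{div}(g|_{\tilde C})\ge kB_1+B_{\rm red}.
\end{equation}

Choose $H_0\in|H|$ disjoint from $D$. For a rational number $\eta\in(0,1)$, put
$$\Delta:=(1-\eta)(H_1+\dots+H_{n-1})+\eta(n-1)H_0+\frac1k\operatorname{div}(g).$$
Then $N\Delta\in|NM|$ for sufficiently divisible $N$. Near each point of $D$, the divisor $\Delta$ has normal crossings and coefficients less than $1$. So $\cJ(\Delta)$ is trivial at these points.

\smallskip
\emph{Step 2: For small $\eta$, we have $\cJ(\Delta)\cdot\cO_{\tilde C}\subset\cO_{\tilde C}(-B)$.}

Let $o$ be a point of $B$, and put $\beta:=\ord_oB_0$ and $\beta':=\ord_oB_1$. Take coordinates $(\zeta,y_1,\dots,y_{n-1})$ centered at $o$ with $\tilde C=\{y=0\}$. Write
$$h_i=\sum_ja_{ij}(\zeta)y_j+O(|y|^2).$$
Then $\det(a_{ij})$ has order $\beta$. Using the Smith normal form of $(a_{ij})$ over $\mathbb{C}\{\zeta\}$, we can change the coordinates $y$ so that every $h_i$ lies in the ideal
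$$(\zeta^{\beta_1}y_1,\dots,\zeta^{\beta_{n-1}}y_{n-1})+(y_1,\dots,y_{n-1})^2,$$
where $\beta_j\ge0$ and $\sum_j\beta_j=\beta$.

Fix an integer $R\ge2\beta+k\beta'+1$. Let $v$ be the monomial valuation with $v(\zeta)=1$ and $v(y_j)=R-\beta_j$. Then $v(h_i)\ge R$, and $v(g)\ge k\beta'+1$ by \eqref{eq:g}. The valuation $v$ is divisorial, with log discrepancy
$$A(v)=1+(n-1)R-\beta.$$
Every $u\in\cJ(\Delta)_o$ satisfies $v(u)+A(v)>v(\Delta)$ (see \cite[Chapter 9]{Laz}). Hence
$$v(u)>\beta+\beta'-1+\frac1k-\eta(n-1)R.$$
If $\eta(n-1)R\le1/k$, it follows that $\ord_o(u|_{\tilde C})\ge v(u)\ge\beta+\beta'$. Since $B$ has finitely many points, one value of $\eta$ works for all of them. We fix such an $\eta$.

\smallskip
\emph{Step 3: Conclusion.}

Put $P:=K_{X_1}\otimes M\otimes p^*L$ and $\mathcal{G}:=p_*(P\otimes\cJ(\Delta))$. As $p^{-1}(x)$ is finite, $\mathcal{G}_x$ is the direct sum of the stalks of $P\otimes\cJ(\Delta)$ at the points of $p^{-1}(x)$. As $\cJ(\Delta)$ is trivial at the points of $D$, the restriction map
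$$\mathcal{G}_x\to H^0(D,P|_D)$$
is onto. It vanishes on $\fm^{s+1}\mathcal{G}_x$ by the definition of $D$.

Suppose that $\mathcal{G}$ generates $s$-jets at $x$. Then $H^0(X,\mathcal{G})\to H^0(D,P|_D)$ is onto. By Step 2 and \eqref{eq:adj}, this map factors through $H^0(\tilde C,K_{\tilde C}(D))$. Hence its rank is at most
$$h^0(K_{\tilde C}(D))-h^0(K_{\tilde C})=\deg D-1,$$
which is a contradiction.

By Lemma \ref{lem:cyclic}, applied to $N\Delta$, the sheaf $\mathcal{G}$ is a direct summand of $\pi'_*K_{Y'}\otimes L$, where $\pi'$ is the composition $Y'\to X_1\to X$. So $\pi'_*K_{Y'}\otimes L$ does not generate $s$-jets at $x$. This sheaf is a direct sum over the connected components of $Y'$, and each component is generically finite and surjective over $X$. One of them is the required $Y$. \qed

\section{Proofs of Theorem \ref{thm:PS} and Remark \ref{rem:ideal}}

\begin{proof}[Proof of Theorem \ref{thm:PS}]
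It suffices to treat $n=2$. For $n>2$, multiply $X$ and $Y$ by $\mathbb{P}^{n-2}$ and replace $L$ by $L\boxtimes\cO(1)$. The new sheaves restrict to the old ones on $X\times\{{\rm point}\}$, so they are not globally generated.

Fix an integer $e>m$, and put $N:=e^2$.

\smallskip
\emph{Step 1: Miranda's surface.}

Let $C_0\subset\mathbb{P}^2$ be the irreducible curve of degree $e+1$ with affine equation $z_1^e-z_2^e+z_1^{e+1}=0$. It has an ordinary point of multiplicity $e$ at the origin. Among the plane curves of degree $e+1\ge3$, those which are reducible or nonreduced form a set of codimension at least two. Hence all members of a general pencil containing $C_0$ are irreducible and reduced.

Blow up the $(e+1)^2$ base points of such a pencil. We get a surface $X$ fibered over $\mathbb{P}^1$, with integral fibers. Let $C\cong C_0$ be the fiber given by $C_0$, let $x$ be its singular point, and let $S$ be one of the exceptional curves. Put $L:=\cO_X(2C+S)$. Then $L^2=3$ and $L\cdot C=L\cdot S=1$. Every irreducible curve which is neither $S$ nor a fiber meets $C$, and so has positive $L$-degree. By the Nakai--Moishezon criterion, $L$ is ample.

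Let $\mu:X'\to X$ be the blow-up of $x$, let $T$ be its exceptional curve, and let $C'$ be the strict transform of $C$. Projection from the origin shows that $C'\cong\mathbb{P}^1$. The curves $C'$ and $T$ meet in $e$ distinct points, and
$$C'^2=-N,\qquad K_{X'}\cdot C'=N-2,\qquad\mu^*L\cdot C'=1.$$

\smallskip
\emph{Step 2: A cyclic covering.}

Let $A$ be an ample divisor on $X'$, and put $H:=jNA-\mu^*L$. For large $j$, the divisor $H$ is very ample and $H^1(X',NH)=0$. Put $r:=H\cdot C'$. Then $N$ divides $r+1$.

For $0\le i\le r$, the degree of $NH+iC'$ on $C'$ is $N(r-i)\ge0$. By induction on $i$, we get $H^1(X',NH+iC')=0$ for these $i$. Therefore $NH+rC'$ has a section which vanishes nowhere on $C'$, and so $|NH+rC'|$ is base point free. A general member $\Gamma$ of this system is smooth, disjoint from $C'$, and transversal to $T$.

Put $M:=H+\frac{r+1}NC'$. Then
$$\Gamma+C'\in|NM|,\qquad M\cdot C'=-1,\qquad M\cdot T\ge e+1.$$
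Let $g:Y\to X'$ be the cyclic covering of degree $N$ branched along the smooth curve $\Gamma+C'$, and let $\pi:=\mu\circ g$. The surface $Y$ is smooth and connected. We have $K_Y=g^*G$, where $G:=K_{X'}+(N-1)M$, and
$$G\cdot C'=-1,\qquad b:=G\cdot T\ge e.$$

\smallskip
\emph{Step 3: Failure of global generation.}

Write $G=\mu^*G_0-bT$, where $G_0$ is a line bundle on $X$. Since $\cO_{X'}$ is a direct summand of $g_*\cO_Y$, the sheaf
$$\mu_*G^k=G_0^k\otimes\fm^{kb}$$
is a direct summand of $\pi_*K_Y^k$.

Suppose that $\mu_*G^k\otimes L^l$ is globally generated at $x$. Then the restriction map
$$H^0(X',kG+l\mu^*L)\to H^0(T,\cO_T(kb))\cong\fm^{kb}/\fm^{kb+1}$$
is onto. As $kb\ge e$, the sections of $kG+l\mu^*L$ take arbitrary values at the $e$ points of $T\cap C'$. But this line bundle has degree $l-k$ on $C'\cong\mathbb{P}^1$. Hence $l-k+1\ge e$, and so $l\ge e>m$. This proves the theorem with $\pi$ generically finite.

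\smallskip
\emph{Step 4: Connected fibers.}

Let $\Lambda\cong\mathbb{Z}/N$ be the Galois group of $g$. Let $R'\to R$ be a connected unramified $\Lambda$-covering of a curve $R$ of genus two. The diagonal action of $\Lambda$ on $Y\times R'$ is free, so $Y_1:=(Y\times R')/\Lambda$ is a projective manifold. The natural map $g_1:Y_1\to X'$ has connected fibers, and hence so does $\mu\circ g_1$. We have
$$g_{1*}K_{Y_1}^k=\big(g_*K_Y^k\otimes H^0(R',K_{R'}^k)\big)^\Lambda.$$
The eigenspace of $H^0(R',K^k_{R'})$ for any character of $\Lambda$ has the form $H^0(R,K_R^k\otimes Q)$ with $\deg Q=0$. It is nonzero by the Riemann--Roch theorem. Since $G^k$ is an eigensheaf of $g_*K_Y^k$, it is a direct summand of $g_{1*}K_{Y_1}^k$. Thus Step 3 applies to $\mu\circ g_1$ as well.
\end{proof}

\begin{proof}[Proof of Remark \ref{rem:ideal}]
Keep the notation above, and write $M=\mu^*M_0-cT$. Then $b=(N-1)c-1$. The divisor $B:=\mu_*(\Gamma+C')$ belongs to $|NM_0|$, and $\mu^*B=\Gamma+C'+NcT$ has normal crossing support. Hence $\cJ(\frac{N-1}NB)=\fm^b$. Let $h$ be the singular metric on $E:=M_0^{N-1}$ defined by $\frac{N-1}NB$. Then $K_X\otimes\mathcal{E}(h)=\mu_*G$, and Step 3 applies with $k=1$.
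\end{proof}

\section{Proofs of Corollary \ref{cor:opt} and Corollary \ref{cor:pluri}}

\begin{proof}[Proof of Corollary \ref{cor:opt}]
Theorem \ref{thm:nec} gives the lower bound. For the upper bound, apply Theorem \ref{thm:suff} to $E=\pi^*L^l$ with its smooth metric and $t=l$.

Let $n=2$. Then $\varepsilon_2\ge\sqrt{L^2}\ge1$, which gives the bound $2$. Ein--Lazarsfeld \cite{EL} proved that $\varepsilon(L,x)\ge1$ for all but countably many $x\in X$. At every point where this holds, $\pi_*K_Y\otimes L^3$ is globally generated by Theorem \ref{thm:suff}. The set where this sheaf is not globally generated is Zariski closed and countable, so it is finite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pluri}]
We use the descent argument of Popa--Schnell \cite{PS}. We may assume that $\pi_*K_Y^k\ne0$. Let $l_0$ be the least nonnegative integer such that $\pi_*K_Y^k\otimes L^l$ is globally generated for all $l\ge l_0$. Suppose that $l_0>k(\tau(L)+1)$, and put $t:=l_0/k-1>\tau(L)$.

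Let $u_1,\dots,u_r$ be a basis of $H^0(Y,K_Y^k\otimes\pi^*L^{l_0})$, and let $\phi$ be the local weight of the smooth metric of $L$. The local weights
$$\frac{k-1}k\log\sum_i|u_i|^2+t\phi$$
define a singular metric $h$ on $E:=K_Y^{k-1}\otimes\pi^*L^{l_0-1}$, with curvature at least $t\pi^*\omega$.

After trivializing $L$ near a point $x$, every germ $u\in\pi_*(K_Y\otimes E)_x$ is an $\cO_{X,x}$-linear combination of the $u_i$. Hence $|u|_h^2$ is locally bounded, and
$$\pi_*(K_Y\otimes\mathcal{E}(h))=\pi_*K_Y^k\otimes L^{l_0-1}.$$
By Theorem \ref{thm:suff} with $s=0$, this sheaf is globally generated. This contradicts the choice of $l_0$.
\end{proof}

\section{Appendix: Proof of Lemma \ref{lem:L2}}

We first choose a Stein open set $W\subset Y^\circ\cap\pi^{-1}(U\backslash Z)$ whose complement in $\pi^{-1}(U)$ is a nowhere dense analytic subset. If $U=X$, any nonempty affine Zariski open subset of $Y^\circ\backslash\pi^{-1}(Z)$ will do. If $U$ is a ball, take a nonzero $w\in\cO(U)$ vanishing on $Z$ and a nonempty affine open set $Y_0\subset Y^\circ$, and put
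$$W:=Y_0\cap\pi^{-1}(U\backslash\{w=0\}).$$
This set is Stein, because it embeds as a closed submanifold of $Y_0\times(U\backslash\{w=0\})$.

Let $\vartheta\ge0$ be a smooth strictly plurisubharmonic function on $W$. For $j\ge1$ put
$$\Phi_j:=\Phi+\frac\vartheta j,\qquad\gamma_j:=t\pi^*\omega+\ddbar\Phi_j>0.$$
The hypothesis on $\chi$ gives $|\bar\partial\chi|^2_{\gamma_j}\le A$ on $W$. The form $v:=\bar\partial(\chi f)$ is smooth and $\bar\partial$-closed on $W$, and
$$|v|^2_{\gamma_j,h}dV_{\gamma_j}=|\bar\partial\chi|^2_{\gamma_j}|f|^2_h.$$
By Definition \ref{def:nak}, there are forms $u_j$ on $W$ with
$$\bar\partial u_j=v\quad\text{and}\quad\int_W|u_j|^2_he^{-\Phi_j}\le AI.$$

The weights $e^{-\Phi_j}$ increase to $e^{-\Phi}$. By a diagonal argument, a subsequence of $(u_j)$ converges weakly in $L^2(W,he^{-\Phi_i})$ for every $i$. Let $u$ be the limit. Since $h$ is locally bounded below, the convergence also holds in the sense of distributions, so $\bar\partial u=v$. Monotone convergence gives $\int_W|u|^2_he^{-\Phi}\le AI$.

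The form $F:=\chi f-u$ is holomorphic on $W$. Since $he^{-\Phi}$ is locally bounded below on $\pi^{-1}(U)$, the form $F$ is locally square integrable on $\pi^{-1}(U)$ with respect to a smooth metric. Hence it extends holomorphically to $\pi^{-1}(U)$, and the extension satisfies the required estimate. \qed

\end{document}
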